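\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
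\newcommand{\fr}{\mathfrak r}
\newcommand{\sH}{\mathsf H}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vd}{vd}

\begin{document}

\title[Generators and standard conjectures for Higgs moduli]{On Generators and the Standard Conjectures for Moduli of $G$-Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give generators for the cohomology of the moduli space of stable parabolic $G$-Higgs bundles on a curve $C$, with generic weights, for every reductive group $G$. They come, through algebraic correspondences, from Hurwitz spaces of branched covers of $C$. The Galois groups of the covers are trivial for $GL_n$, elementary abelian $2$-groups for symplectic and orthogonal groups, and subgroups of $S_5$ for adjoint exceptional groups. We also prove that the projective compactification of the moduli space satisfies Grothendieck's standard conjectures, again for every $G$. The proofs stratify the nilpotent cone by generic orbit, and combine Artin vanishing with the Fourier transform on prehomogeneous vector spaces.
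\end{abstract}

\maketitle

\section{Introduction}
Fix a smooth projective curve $C$ over $\CC$ of genus at least $2$, a nonempty finite subset $\Sigma\subset C$, and a connected reductive group $G$. Consider semistable $G$-Higgs bundles of a fixed topological type, with parabolic structures (possibly trivial) along $\Sigma$. The Higgs field may be twisted by the canonical bundle or by a line bundle of larger degree. Assume that semistability and stability coincide, as they do for any $G$ when the parabolic weights are generic. We study:
\begin{itemize}
\item the coarse moduli space $M$, on which $\Gm$ acts by scaling the Higgs field;
\item its fixed locus $M^{\Gm}$, which parametrizes systems of Hodge bundles;
\item the compactification $\overline M=\big((M\times\mathbb A^1)\smallsetminus(\Lambda\times 0)\big)/\Gm$ of \cite{Ha,dC}, where $\Lambda\subset M$ is the nilpotent cone.
\end{itemize}
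The last two are projective orbifolds. Cohomology and Chow groups always have rational coefficients.

\subsection{Tautological Classes}
For $GL_n$ in coprime degree, the Kirwan map, which restricts classes from $\Bun(G,C)$ to the stack of semistable Higgs bundles, is surjective. This was proved by Hausel--Thaddeus \cite{HT} in rank two and by Markman \cite{Ma} in general. Hoskins and Pepin Lehalleur \cite{HP}, building on \cite{GHS}, proved a motivic counterpart: the motive of $M$ is generated by that of $C$. In particular the components of $M^{\Gm}$ satisfy the standard conjectures.

Cliff, Nevins and Shen \cite{CNS} showed that Kirwan surjectivity fails whenever $Z(G)$ is disconnected, and already for $SL_n$ the motive of $C$ does not suffice \cite{FHP}. There has been recent progress for general $G$, notably Su's proof of $P=W$ \cite{Su}, which avoids the use of generators. But we know of no published description of generators outside type $A$, and of no proof of the standard conjectures there. We supply both.

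\subsection{Hurwitz Spaces}\label{sec:hur}
Let $\Conf_n$ be the space of $n$ distinct ordered points of $C\smallsetminus\Sigma$, and fix a tangential base point at a point of $\Sigma$. For a finite group $\Gamma$, the {\em Hurwitz space} $\Hur_n(\Gamma)$ is the finite \'etale cover of $\Conf_n$ that parametrizes:
\begin{itemize}
\item a $\Gamma$-Galois cover $\wt C\to C$, possibly disconnected, which is \'etale away from $\Sigma\cup\{x_1,\dots,x_n\}$ and trivialized at the base point;
\item a point of $\wt C$ above each point of $\Sigma\cup\{x_1,\dots,x_n\}$.
\end{itemize}

For a nilpotent $e\in\fg$, let $Z_e\subset G$ be the centralizer of an $\mathfrak{sl}_2$-triple containing $e$. Let $N_e\subset Z_e$ be the common normalizer of a Borel subgroup of $Z_e^\circ$ and a maximal torus in it. Then $N_e^\circ$ is a torus and $\pi_0(N_e)=\pi_0(Z_e)$. Choose a finite subgroup $\Gamma_e\subset N_e$ meeting every component; one exists by \cite[Lemme 5.11]{BoS}. Finally choose {\em any} smooth projective compactification of each $\Hur_n(\Gamma_e)$, and let $\mathscr H$ be the set of connected components of these compactifications.

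\subsection{Main Theorem}
\begin{thm}\label{main}
Let $G$ be any connected reductive group, and let $X$ be a connected component of $\overline M$ or of $M^{\Gm}$.
\begin{enumerate}
\item The diagonal of $X$ is rationally equivalent to a finite sum of correspondences that factor through members of $\mathscr H$. Thus the Chow motive of $X$ is a direct summand of a finite sum of Tate twists of their motives. Moreover there are $H_j\in\mathscr H$ and cycles on $H_j\times M$ inducing a surjection
\[
\bigoplus_j H^*(H_j)\longrightarrow H^*(M).
\]
\item $X$ satisfies the Lefschetz standard conjecture. Hence its K\"unneth projectors are algebraic, and homological and numerical equivalence agree on all its powers.
\item Let $M^{\mathrm{ss}}$ be a component of the usual, singular, moduli space of semistable $G$-Higgs bundles without parabolic structure. Each Hodge structure $IH^k(M^{\mathrm{ss}})$ is a direct summand of a finite sum of Tate twists of cohomology groups of members of $\mathscr H$.
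\end{enumerate}
\end{thm}

The covers that are needed are small.
\begin{prop}\label{groups}
One can take $\Gamma_e$ to be trivial for $GL_n$ and $PGL_n$; an elementary abelian $2$-group for $Sp_{2n}$, $SO_n$ and their adjoint groups; and isomorphic to a subgroup of $S_5$ for every adjoint exceptional group.
\end{prop}

When $\Gamma_e$ is trivial we may take $\mathscr H=\{C^n\}$, which recovers the generation theorem of \cite{HP}. In general part (2) is not a formal consequence of part (1), because we do not know the standard conjectures for arbitrary Hurwitz spaces. We do not obtain a formula for the Betti numbers of $M$, and we make no assertion about the ordinary cohomology of the singular moduli stack.

\subsection{Strategy of Proof}
We work with the stack of {\em all} nilpotent Higgs bundles. The properties we prove pass to open substacks, so stability can be imposed at the end (Section \ref{sec:gen}). As Schiffmann and Mellit did for $GL_n$ \cite{Sch,Me}, we stratify by the generic orbit of the Higgs field. Parabolic reduction replaces each stratum by a stack $\cQ$ of sections of a prehomogeneous vector space that lie generically in the open orbit (Section \ref{sec:red}; compare \cite{BCGT}). Up to a divisor and local modifications, a point of $\cQ$ is a $\Gamma_e$-cover of $C$, and the modifications are controlled by Springer fibers (Sections \ref{sec:local} and \ref{sec:covers}). This gives part (1).

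For part (2) we play $\cQ$ against its Serre dual. The discriminant maps $\cQ$ to a symmetric power of $C$. Using a Fourier transform computed by Gyoja \cite{Gy}, we show that classes below the middle degree on the base come from stacks of the same kind whose duals have smaller dimension. The remaining classes are handled along the fibers, whose pure homology comes from products of curves. An induction then proves the standard conjectures (Section \ref{sec:lef}).

\section{Conventions and Basics of Parabolic Higgs Bundles}
\subsection{Conventions}
Our stacks are locally of finite type over $\CC$, and their finite type open substacks are quotients of algebraic spaces by linear algebraic groups. Chow groups are those of \cite{EG,Kr}. A {\em projective orbifold} is the coarse space, assumed projective, of a smooth proper Deligne--Mumford stack of pure dimension. Weights refer to mixed Hodge modules \cite{Sa}.

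For a cocharacter $\lambda$, we write $V^{\lambda\ge w}$ for the sum of the weight spaces of weight at least $w$ in a representation $V$. We write $P_\lambda$ for the parabolic subgroup whose Lie algebra has weights at least $0$. The bundle associated to $V$ and a principal bundle $E$ is $V_E$.

\subsection{Parabolic Structures}
We regard parabolic bundles as bundles on a root stack $\cC\to C$ \cite{BS}. A Higgs field is a section of $\fg_E\otimes\cL$ for a line bundle $\cL$ on $\cC$. A {\em topological type} is a connected component of $\Bun(G,\cC)$. The dictionary includes the following case.

\begin{fact}\label{dictionary}
Let $V$ be a representation of $G$, $y$ a non-stacky point, $\lambda$ a cocharacter and $w\in\mathbb Z$. Consider pairs $(E,\phi)$, $\phi\in H^0(V_E\otimes\cL)$, with a reduction of $E_y$ to $P_\lambda$ for which $\phi(y)\in V^{\lambda\ge w}$. For any $r\gg0$, these are the same as the pairs of local type $\lambda/r$ on the $r$-th root stack at $y$, with twist $\cL(-wy/r)$.
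\end{fact}

Next suppose that $\cL=\omega_\cC$ or $\deg\cL>\deg\omega_\cC$, and fix a topological type for which semistable Higgs bundles are stable. Let $\cM$ be their stack. Let $\cM'\to\cM$ be the torus torsor of trivializations of $E/[G,G]$ at a fixed non-stacky point. We use the following standard facts; see \cite{Fa,dC}, and note that $\cC$ is the quotient of a curve by a finite group.

\begin{fact}\label{moduli}
The stack $\cM'$ is smooth, separated and Deligne--Mumford, with quasi-projective coarse space $M$. The Hitchin map of $M$ is proper. Consequently $H^*(M)$ is pure and $\overline M$ is a projective orbifold.
\end{fact}

\subsection{Proof of Proposition \ref{groups}}
For $GL_n$ the groups $Z_e$ are connected. For $Sp_{2n}$ and $O_n$ they are products of symplectic and orthogonal groups. In each orthogonal factor take an involution of determinant $-1$ that normalizes a Borel pair. For $SO_n$ intersect the resulting group with $SO_n$, and for adjoint groups take its image.

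Let $G$ be adjoint and exceptional, and put $S=N_e^\circ$. Then $\pi_0(N_e)\cong S_k$ with $k\le5$, and $S$ is trivial if $k\ge4$ \cite{So}. If $k=2$, take $g\in N_e\smallsetminus S$. The group $S^g$ is the product of a torus and an elementary abelian $2$-group, so after multiplying $g$ by an element of that torus we have $g^4=1$. If $k=3$, the tables of \cite{So} show that each element of $S_3$ lifts to an element of $Z_e$ of the same order. Being semisimple, the lift is $Z_e^\circ$-conjugate into $N_e$. So the extension of $S_3$ by the abelian group $S$ splits over each Sylow subgroup, and therefore splits. \qed

\section{Generation by Correspondences and Localization}\label{sec:gen}
\subsection{Two Notions of Generation}
For a stack $X$ of finite type, let $\sH(X)=\bigoplus_kW_{-k}H_k^{BM}(X)$ be the lowest weight part of Borel--Moore homology. Let $\mathscr S$ be a class of projective orbifolds.

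\begin{defn}
We call $X$ {\em homologically generated} by $\mathscr S$ if $\sH(X)$ is spanned by the subspaces $\gamma_*H^*(A)$, for $A\in\mathscr S$ and $\gamma\in\CH(A\times X)$. We call $X$ {\em Chow generated} by $\mathscr S$ if, for every variety $T$, the group $\CH(T\times X)$ is spanned by the composites $\gamma\circ\alpha$, with $\gamma$ as before and $\alpha\in\CH(T\times A)$. A stack locally of finite type has either property if all its finite type open substacks do.
\end{defn}

For $\mathscr S=\{\mathrm{pt}\}$ the second notion is the Chow--K\"unneth generation property, and the next lemma follows the pattern of \cite{CL}. The word ``generated'' alone refers to either notion.

\begin{lemma}\label{perm}\mbox{}
\begin{enumerate}
\item An open substack of a generated stack is generated. If a closed substack and its complement are generated, so is the whole.
\item The image of a generated stack under a proper representable morphism is generated. A separated Deligne--Mumford stack is generated if and only if its coarse space is.
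\item If $X'\to X$ is a torsor under a connected solvable group, or a flag bundle for a connected reductive group, then $X'$ is generated if and only if $X$ is.
\item If $X$ is generated, so is any torsor under a vector bundle stack on $X$. So is any affine space fibration over $X$, if $X$ is Deligne--Mumford.
\item If $\Gm$ acts on a generated variety $X$, then $X^{\Gm}$ is generated.
\item If $X$ is generated by $\mathscr S$ and a variety $X'$ is generated by $\mathscr S'$, then $X\times X'$ is generated by the products $A\times A'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\mathsf A(X)$ for $\sH(X)$ or $\CH(T\times X)$. Proper pushforward, flat pullback, Gysin maps and Chern classes commute with the action of correspondences. Part (1) follows from the exact sequence $\mathsf A(Z)\to\mathsf A(X)\to\mathsf A(X\smallsetminus Z)\to0$, since correspondences extend by closure. Part (2) holds because pushforward along a proper surjection is surjective on $\mathsf A$, and is bijective for a coarse space map.

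For a $\Gm$-torsor, $\mathsf A(X')=\mathsf A(X)/c_1\mathsf A(X)$ and correspondences lift to $X$. So (3) follows in this case, using descending induction on the degree in one direction. For $\mathbb G_a$-torsors use homotopy invariance, and for flag bundles the rational Leray--Hirsch theorem. In (4), pullback is surjective for affine space fibrations and for vector bundle stacks \cite[Proposition 4.3.2]{Kr}. If $X'$ is a torsor under a vector bundle stack, then $X'\times\Gm$ is open in the vector bundle stack given by the corresponding extension of $\cO_X$.

For (5), the stack $[X/\Gm]$ is generated by (3). Pushforward $\mathsf A(X^{\Gm})[u]\to\mathsf A([X/\Gm])$ becomes bijective after inverting $u$, by the localization theorem \cite{EG2}, and the same holds for groups of correspondences. So for $c\in\mathsf A(X^{\Gm})$, some $u^kc$ is a sum of classes obtained from correspondences in $\CH(A\times X^{\Gm})[u]$. Take the coefficient of $u^k$. Part (6) follows from the K\"unneth formula, or from applying the definition twice.
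\end{proof}

The next lemma is a form of Cayley's trick; compare \cite{Ji}.
\begin{lemma}\label{dual}
Let $f:\cE_0\to\cE_1$ be a map of vector bundles on a generated stack. If the total space of $\ker f$ is generated, so is that of $\ker f^*$.
\end{lemma}
\begin{proof}
We may assume $\cE_0\neq0$. Let $Y\subset\mathbb P(\cE_0)\times\cE_1^*$ be defined by $\langle f\phi,\psi\rangle=0$, all products being over the base. It is a vector bundle over $\mathbb P(\ker f)$ and over its complement, so it is generated. On $Y$, the element $f^*\psi$ is a section of $(\cE_0/\cO(-1))^*$ with zero locus $Y_0=\mathbb P(\cE_0)\times\ker f^*$. The localized top Chern class, followed by pushforward, gives a map $\mathsf A(Y)\to\mathsf A(\ker f^*)$. It is surjective, because its composite with $\mathsf A(\ker f^*)\to\mathsf A(Y_0)\to\mathsf A(Y)$ is $\pm1$.
\end{proof}

\subsection{A Criterion for the Lefschetz Standard Conjecture}
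Let $\mathscr B$ be the class of projective orbifolds satisfying the Lefschetz standard conjecture. Call a stack {\em standard} if it is homologically generated by $\mathscr B$. Write $\sN(X)\subset\sH(X)$ for the span of all $\gamma_*H^*(A)$ with $A\in\mathscr B$.

We recall three facts from \cite{Kl}. The class $\mathscr B$ contains curves and is closed under products. If $A\in\mathscr B$, then $H^i(A)^\vee$ is polarized by an algebraic class in $H^i(A)^{\otimes2}$. An orbifold of dimension $n$ lies in $\mathscr B$ as soon as, for each $j>0$, some algebraic correspondence induces an isomorphism $H^{n+j}\to H^{n-j}$.

Pushing polarizations forward and adding them gives the following, which is Arapura's argument \cite{Ar}.
\begin{lemma}\label{polar}
Let $X$ be a projective variety. For each $i$ there is a cycle on $X\times X$ whose class lies in $\sN_i(X)^{\otimes2}$ and polarizes $\sN_i(X)^\vee$. In particular a standard projective orbifold lies in $\mathscr B$.
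\end{lemma}

Now let $F$ be a projective orbifold of dimension $n$, and $\pi:F\to B$ a morphism to a projective variety. Put $K=R\pi_*\Q[n]$ and $\mathbb H^j=H^{n+j}(F)$. Let $\sP_k\mathbb H^j$ be the image of $H^j(B,{}^p\tau_{\le k}K)$, so that $\operatorname{gr}_k^{\sP}\mathbb H^j=H^{j-k}(B,\pH^kK)$. A cycle of dimension $n+k$ on $F\times_BF$ defines a morphism $K\to K[-2k]$ that induces its usual action on cohomology \cite{CH}. The next lemma is a relative Lefschetz standard conjecture, in the sense studied in \cite{ACLS}.

\begin{lemma}\label{relative}
Suppose the fibers of $\pi$ are standard. Then for each $k>0$ some cycle on $F\times_BF$ induces an isomorphism $\pH^kK\to\pH^{-k}K$.
\end{lemma}
\begin{proof}
Write $\pH^kK=\bigoplus_ZIC(Z,\cV_Z^k)$. It suffices to find, for each support $Z$, a cycle inducing an isomorphism on the $Z$-summands; a general linear combination then works.

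Let $z=\dim Z$ and $i=n-z+k$, and let $b\in Z$ be general. Restrict $K$ to a normal slice at $b$, as in \cite{dCM}. Taking the costalk and the stalk exhibits $\cV_{Z,b}^{-k}$ as a quotient of $H_i(F_b)$, pure of weight $-i$, and $\cV_{Z,b}^k$ as the dual subspace of $H^i(F_b)$. So $\cV_{Z,b}^{-k}$ is a quotient of $\sH_i(F_b)=\sN_i(F_b)$. By Lemma \ref{polar}, some $i$-cycle $\xi_b$ on $F_b\times F_b$ polarizes $\cV_{Z,b}^k$.

Cycles in the fibers form countably many families. Hence there is a family over an irreducible variety $Z'$, dominating $Z$, in which the $\xi_b$ are Zariski dense. After shrinking $Z'$ its classes are flat, so they are all polarizations. Cut $Z'$ down to be generically finite over $Z$, push the total cycle forward to $F\times_BF$, and take its closure. It has dimension $i+z=n+k$. At a general $b$ it induces the map $\cV_{Z,b}^k\to\cV_{Z,b}^{-k}$ given by a sum of polarizations, which is an isomorphism.
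\end{proof}

\begin{prop}\label{criterion}
Suppose the fibers of $\pi$ are standard, and regard $\sN=\sN(F)$ as a graded subspace of $\mathbb H^*$. If $\mathbb H^j=\sN^j+\sP_j\mathbb H^j$ for all $j\in\mathbb Z$, then $F\in\mathscr B$.
\end{prop}
\begin{proof}
Let $\mathsf D=\sN^\perp$ for the Poincar\'e pairing. Both $\sN$ and $\mathsf D$ are sub-Hodge structures, stable under all algebraic self-correspondences of $F$. The annihilator of $\sP_{-j}\mathbb H^{-j}$ is $\sP_{j-1}\mathbb H^j$, so the hypothesis gives
\begin{equation}\label{perp}
\mathsf D^j\cap\sP_{j-1}\mathbb H^j=0\qquad\text{for all }j.
\end{equation}
Let $\eta$ be an ample class on $B$. Suppose $x\in\mathsf D^j$ lies in $\sP_k$ but not in $\sP_{k-1}$, with $k>j$. By hard Lefschetz for $\pH^kK$, the class $\eta^{k-j}x\in\mathsf D^{2k-j}\cap\sP_k$ is nonzero, contradicting \eqref{perp}. Thus $\mathsf D^j$ lies in $\sP_j$ and injects into $H^0(B,\pH^jK)$.

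Let $j>0$. The cycle $\theta$ of Lemma \ref{relative} therefore maps $\mathsf D^j$ injectively to $\mathsf D^{-j}$. For an ample class $\omega$ on $F$, the map $\omega^j:\mathsf D^{-j}\to\mathsf D^j$ is also injective. So both maps are bijective. By the Hodge--Riemann relations the pairing is nondegenerate on $\mathsf D$, and $\mathbb H^*=\sN\oplus\mathsf D$.

Lemma \ref{polar} now gives a correspondence $\theta'$ that kills $\mathsf D^j$ and maps $\sN^j$ isomorphically to $\sN^{-j}$. For $c\gg0$, the map $\theta+c\theta':\mathbb H^j\to\mathbb H^{-j}$ is an isomorphism.
\end{proof}

\section{Nilpotent Higgs Fields and Parabolic Reductions}\label{sec:red}
\subsection{Graded Pairs}
Let $\mu_m$ or $\Gm$ act on a connected reductive group $G$. Let $G_0$ be the identity component of the fixed subgroup and $\fg_1\subset\fg$ the subspace of weight one. We call $(G_0,\fg_1)$ a {\em graded pair}, of {\em size} $\dim G_0+\dim\fg_1$. The case $m=1$ is $(G,\fg)$.

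There are finitely many nilpotent $G_0$-orbits in $\fg_1$, and each nilpotent $e$ lies in an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fg_0$ and $f\in\fg_{-1}$ \cite{Vi}. We view $h$ as a cocharacter. The stabilizer of $e$ in $G_0$ is the semidirect product of the centralizer $Z_e\subset G_0$ of the triple and a unipotent group with positive $h$-weights. Define $N_e$ and $\Gamma_e$ as in Section \ref{sec:hur}.

Given any root stack $\cC$ and any $\cL$, let $\cN$ be the stack of $G_0$-bundles $E$ on $\cC$ with a nilpotent section $\phi$ of $(\fg_1)_E\otimes\cL$. It is stratified by the substacks $\cN_e$ on which $\phi$ lies generically in $G_0e$.

\subsection{Reduction to a Levi Subgroup}
Let $\nu$ be a cocharacter of $Z_e$. Put $\lambda=kh+\nu$ and $w=2k$ with $k\gg0$, and set
\[
P=P_\lambda\subset G_0,\qquad L=Z_{G_0}(\lambda),\qquad U=\fg_1^{\lambda\ge w},\qquad V=\fg_1^{\lambda=w}.
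\]
By $\mathfrak{sl}_2$-theory,
\begin{equation}\label{surj}
\ad e:\fg_0^{\lambda=j}\longrightarrow\fg_1^{\lambda=w+j}\quad\text{is surjective for all }j\ge0.
\end{equation}
Hence $O=Le$ is open in $V$, and $Pe$ is its preimage in $U$. Let $\cQ$ be the stack of $L$-bundles with a section of $V_E\otimes\cL$ lying generically in $O$. Let $\cP$ be the stack of $P$-bundles with a section of $U_E\otimes\cL$ lying generically in $Pe$. We have morphisms $\cQ\leftarrow\cP\to\cN_e$.

\begin{prop}\label{reduction}
Suppose that $\cQ\times C^l$ is generated for all $l\ge0$.
\begin{enumerate}
\item In any finite type open substack of $\cN_e$, the image of $\cP$ is a countable union of closed generated substacks.
\item If $\nu$ is the sum of the positive coroots of $Z_e^\circ$, then $\cN_e$ is generated.
\end{enumerate}
\end{prop}
\begin{proof}
Filter $P$ and $U$ by $\lambda$-weights. This factors $\cP\to\cQ$ into steps governed by the two-term complexes $(\fg_0^{\lambda=j})_E\to(\fg_1^{\lambda=w+j})_E\otimes\cL$, for $j>0$. By \eqref{surj} the differential is generically surjective, so it is surjective on $H^1$ and the obstruction space vanishes. Each step is thus a torsor under a vector bundle stack, and $\cP\times C^l$ is generated.

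We now use Drinfeld's compactification. Choose a representation $\mathsf V$ of $G_0$ containing a line with stabilizer $P$. The $G_0$-orbit $J$ of $(P,e)$ in $G_0/P\times G_0e$ is closed, since its fiber $Z_e/(Z_e\cap P)$ over $e$ is complete. It is stable under scaling of the second factor. Let $\overline\cP_d$ classify points of $\cN_e$ with an invertible subsheaf $\ell$, of degree $d$, of the direct image of $\mathsf V_E$ on $C$, such that $(\ell,\phi)$ lies generically in $J$. This says that $(\ell,\phi)$ lies everywhere in the closure of the cone over $J$. So $\overline\cP_d$ is closed in a relative Quot scheme, and is proper over $\cN_e$.

Stratify $\overline\cP_d$ by the degree of the saturation of $\ell$ in $\mathsf V_E$. A point of a stratum consists of a point of $\cP$, given by the saturation, and an effective divisor on $C$. Over a discrete valuation ring mapping to one stratum, the generic saturation extends to a subbundle, since its degree does not jump. Hence each stratum is the image of a proper representable morphism from a union of components of stacks $\cP\times C^l$. So $\overline\cP_d$ is generated. The images of the $\overline\cP_d$ give (1).

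For (2), a point of $\cN_e$ defines a torsor over $\CC(C)$ under the stabilizer of $e$. The associated $\pi_0(Z_e)$-torsor lifts to $\Gamma_e$, because the fundamental group of an affine curve is free. By Steinberg's theorem, $H^1(\CC(C),-)$ vanishes on connected linear groups \cite{St}, so the torsor is induced from this lift. As $\Gamma_e$ fixes $\nu$, it lies in $P$. We get a generic reduction to $P$, which extends over $\cC$. Thus $\cP\to\cN_e$ is surjective. Since $\CC$ is uncountable, finitely many of the closed substacks in (1) cover.
\end{proof}

\subsection{Terminal Pairs}\label{sec:terminal}
Let $R$ be a connected reductive group and $(e,h,f)$ a triple in its Lie algebra $\fr$. Write $\fr^i$ for the $h$-weight spaces. Suppose that all weights are even, and that the centralizer $N\subset R$ of the triple has a torus $S$ as identity component. We then call $(L,V)=(Z_R(h),\fr^2)$ a {\em terminal pair}. It is a graded pair, with open orbit $O=L/N$. The pair $(L,V^*)\cong(L,\fr^{-2})$ is terminal too.

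The pair in Proposition \ref{reduction}(2) is terminal, with $N=N_e$. Indeed, take for $R$ the identity component of the subgroup of $G$ fixed by $\nu$ and by the automorphisms $\zeta\circ\operatorname{Ad}h(t)$ with $\zeta t^2=1$, where $\zeta$ lies in the group defining the grading.

Let $(\ ,\ )$ be the Killing form of $\fr$. The polynomial
\[
\Delta(v)=\prod_{i>0}\det\big((\ad v)^i:\fr^{-i}\to\fr^i\big)^i
\]
on $V$ satisfies $\Delta(\mu(t)v)=t^{(h,\mu)}\Delta(v)$ for every cocharacter $\mu$ of $L$. It is nonzero exactly on $O$, since $\Delta(v)\ne0$ forces $[\fl,v]=V$. On each component of $\cQ$, the divisor of $\Delta(\phi)$ defines a morphism
\[
\pi:\cQ\longrightarrow C^{(d)}
\]
to a symmetric power of $C$. The stack $\cQ$ is smooth, because the differential of its deformation complex $\fl_E\to V_E\otimes\cL$ is generically surjective. The same argument, after twisting by $\cO(-y)$, shows that evaluation $\cQ\to[V/L]$ at a non-stacky point $y$ is smooth.

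\section{Interlude: Local Modifications and Springer Fibers}\label{sec:local}
Let $(L,V)$ be terminal and let $\Gr=L((s))/L[[s]]$. Fix $k\in\mathbb Z$ and a homomorphism $a:\mu_r\to N$. Let $\mu_r$ act on $\Gr$ by loop rotation combined with $a$, and put
\[
Y_{a,k}=\{g\in\Gr\ :\ g^{-1}e\in s^{-k}V[[s]]\}^{\mu_r}.
\]
The following proof adapts the pavings of \cite{GKM}.

\begin{lemma}\label{local}
The intersection of $Y_{a,k}$ with a finite union of Schubert varieties is generated by a point.
\end{lemma}
\begin{proof}
It suffices to treat the intersection with one orbit $L[[s]]s^\lambda$. The map $g\mapsto g^{-1}e$ from $L$ to $V$ is smooth, and so are its jet prolongations. The condition on $gs^\lambda$ is that $g^{-1}e$ lie in a linear subspace of $V[[s]]$ defined on a finite jet. So the intersection is smooth. Loop rotation contracts it to
\[
\{gs^\lambda\ :\ g\in L,\ g^{-1}e\in V^{\lambda\le k}\}^{a},
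\]
over which it is an affine space fibration by Bia{\l}ynicki-Birula's theorem.

The $a$-fixed locus of the flag variety $Ls^\lambda$ is a disjoint union of closed orbits $Hs^{\lambda'}$, where $H=(L^a)^\circ$ and $\lambda'$ is a cocharacter of $H$. The reductive algebra $\fr^a$ contains $e,h,f$. Choose a Borel subalgebra $\mathfrak b\subset\fr^a$ by ordering the roots first by $kh/2-\lambda'$, then by $h$, and then generically. Then $\mathfrak b\cap V=(V^a)^{\lambda'\le k}$, and $\mathfrak b\cap\fl$ stabilizes $s^{\lambda'}$. Hence the part of our variety in $Hs^{\lambda'}$ is the image of the projective variety $\{\mathfrak b'\in H\mathfrak b:e\in\mathfrak b'\}$.

The latter is open and closed in the $h$-fixed locus of the Springer fiber of $e$ in $\fr^a$. Springer fibers have pure Tate motives, by De Concini--Lusztig--Procesi \cite{DLP} and Eberhardt \cite{Eb}, so they are generated by a point in both senses. Apply Lemma \ref{perm}(5).
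\end{proof}

\section{Branched Covers}\label{sec:covers}
Let $(L,V)$ be terminal, and let $\Gamma\subset N$ be a finite subgroup meeting every component. Let $\Sigma$ be nonempty and contain the stacky points of $\cC$.

\begin{prop}\label{covers}\mbox{}
\begin{enumerate}
\item Each $\cQ\times C^l$ is Chow generated by any smooth projective compactifications of the spaces $\Hur_n(\Gamma)$.
\item Each fiber of $\pi$ is homologically generated by products of curves, and so is standard.
\end{enumerate}
\end{prop}
\begin{proof}
The Picard group of $C\smallsetminus\Sigma$ is divisible, and the central cocharacter $h$ has weight $2$ on $V$. So, after twisting $E$ by a line bundle through $h$, we may assume that $\cL$ is trivialized away from $\Sigma$.

Stratify $C^{(d)}$ by the multiplicities at $\Sigma$ and the partition type elsewhere. Each stratum is finitely covered by some $\Conf_n$, and it suffices to treat $\cQ^\circ=\cQ\times_{C^{(d)}}\Conf_n$. Call the points of $\Sigma\cup\{x_1,\dots,x_n\}$ {\em marked}, and let $C^\circ$ be their complement. A point of $\cQ^\circ$ restricts to an $N$-torsor on $C^\circ$, because $[O/L]=BN$.

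{\em Step 1: a family of $N$-torsors.}
Let $\wt C$ be the universal curve over a component of $\Hur_n(\Gamma)$, and let $B$ be its $k$-th fiber power, with tautological points $y_1,\dots,y_k$. Then $B$ is proper over $\Conf_n$. Stratify $B$ by the coincidences among the marked points and the images of the $y_j$. Each component of a stratum is a component of some $\Hur_{n'}(\Gamma)$, so $B$ is Chow generated by the chosen compactifications.

Given cocharacters $\mu_1,\dots,\mu_k$ of $S$, consider the $S$-bundle
\[
\mathcal T=\bigotimes_{j=1}^k\ \bigotimes_{\gamma\in\Gamma}\cO(\gamma y_j)^{\gamma\mu_j}
\]
on the curve $\wt C_B$. It is $\Gamma$-equivariant, with $\Gamma$ acting on $S$ by conjugation. The $N$-torsor $\mathcal T\times^SN$ is then equivariant through $\gamma[t,g]=[\gamma t,\gamma g]$. It descends to an $N$-torsor $E_0$ on $C_B^\circ$.

{\em Step 2: extensions across the marked points.}
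Consider the ind-scheme over $B$ of extensions of $E_0$ to a point of $\cQ^\circ$. At each chosen point of $\wt C$ above a marked point, pick a formal coordinate that is an eigenvector for inertia. Also trivialize each $\cO(y_j)$ formally at all points above the marked points. These choices form a torsor over $B$ under a connected prosolvable group, and they trivialize $\mathcal T$ equivariantly near those points.

Let $r$ be divisible by $|\Gamma|$ and by the orders of the stacky points. At a marked point, pull back to the disc whose coordinate $s$ is a root of the chosen coordinate, of total ramification $r$ over $C$. An extension is then a $\mu_r$-equivariant modification of the trivial $L$-bundle, subject to two conditions. First, $e$ has at most the pole allowed by $\cL$. Second, the bundle descends to $\cC$ and $\Delta(\phi)$ has the prescribed multiplicity; this condition is open and closed. By formal gluing, our ind-scheme becomes, over the torsor, a constant product of open and closed subsets of spaces as in Section \ref{sec:local}.

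Bound the modifications by finite unions of Schubert varieties, and let $Y\to B$ be the resulting reduced scheme. The structure group now acts through a finite-dimensional quotient. By Lemmas \ref{perm} and \ref{local}, $Y$ is generated by any class that generates $B$.

Let $S'$ be the identity component of the group of $\Gamma$-equivariant maps from the set of components of a fiber of $\wt C$ to $S$. This torus is constant over $B$, thanks to the base point. It acts faithfully on $E_0$, hence acts on $Y$, and we obtain a representable morphism
\[
q:[Y/S']\longrightarrow\cQ^\circ .
\]

{\em Step 3: $q$ is proper.}
Take a point $(E,\phi)$ of $\cQ^\circ$ over a discrete valuation ring with uniformizer $\varpi$, and a lift of its generic point to $Y$. The point of $B$ extends uniquely. We then have two $N$-torsors $E_0$ and $E$ on the relative curve $C^\circ$, and an isomorphism $\alpha$ between them on the generic fiber. The induced isomorphism of $\pi_0(N)$-torsors extends by normality. So on $\wt C^\circ$, the isomorphism $\alpha$ is an invariant section of an $S$-torsor, defined off the special fiber.

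Its divisor assigns a cocharacter of $S$, equivariantly, to each component of the special fiber. That is, it is a cocharacter $\mu$ of $S'$. Then $\mu(\varpi)^{-1}\alpha$ extends, and such a correction is unique up to an integral point of $S'$. We obtain integral points of the affine Grassmannians at the marked points. They lie in the closed subscheme $Y$ because their generic points do. This verifies the valuative criterion.

{\em Step 4: the maps $q$ are jointly surjective.}
Given an $N$-torsor on $C^\circ$, lift its $\pi_0(N)$-torsor to $\Gamma$, using that $\pi_1(C^\circ)$ is free. On the resulting cover $\wt C^\circ$, the torsor is induced from an equivariant $S$-bundle. That bundle has an invariant rational section, by Steinberg's theorem for the twisted torus. Since $\Gamma$ acts freely on $\wt C^\circ$, the divisor of the section has the form $\sum_j\sum_\gamma(\gamma\mu_j)\gamma y_j$. So the torsor occurs in Step 1.

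There are countably many maps $q$, so finitely many cover any finite type open substack of $\cQ^\circ$. This proves (1) for $l=0$. For general $l$, add $l$ more points $y_j$ with $\mu_j=0$ and record their images in $C$. For (2), restrict the construction to one point of $\Conf_n$, over which $B$ is a disjoint union of products of curves.
\end{proof}

Together with Proposition \ref{reduction}, this gives:
\begin{corollary}\label{nilhur}
For every graded pair, $\cN$ is Chow generated by any smooth projective compactifications of the spaces $\Hur_n(\Gamma_e)$.
\end{corollary}

\section{A Lefschetz Theorem for the Discriminant Map}\label{sec:lef}
\begin{thm}\label{nilstd}
For every graded pair, every root stack $\cC\to C$ and every $\cL$, the stack $\cN$ is standard.
\end{thm}

\subsection{The Induction}
By Proposition \ref{reduction} it suffices to show that $\cQ$ is standard for each terminal pair $(L,V)$. We induct on the size. If $V=0$, then $L$ is a torus and each component of $\cQ$ is the product of $BL$ and an abelian variety, which is standard. So let $V\ne0$. The theorem holds for all graded pairs of smaller size. In particular $\Bun(L,\cC)$ is standard for every $\cC$.

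A {\em datum} consists of $W\in\{V,V^*\}$, a root stack $\cC$, a twist $\cL$, and a topological type of $L$-bundles. Let $\cX$ be the stack of {\em all} pairs $(E,\phi)$ of that type with $\phi\in H^0(W_E\otimes\cL)$, and let $\cQ\subset\cX$ be the open stratum. The non-open orbits give smaller terminal pairs, so $\cX\smallsetminus\cQ$ is standard. Put
\[
\vd\cX=\chi(W_E\otimes\cL)-\chi(\fl_E).
\]
This is the dimension of $\cQ$ when $\cQ$ is nonempty. An infinitesimal automorphism of a point of $\cQ$ is generically semisimple with constant characteristic polynomial, so it is determined by its value at a general point. Hence automorphism groups have dimension at most $\dim S$, and $\cQ$ is empty if $\vd\cX<-\dim S$.

The dual datum has representation $W^*$ and twist $\cL^{-1}\otimes\omega_\cC$; call its stack $\cX^\vee$. Over a finite type open substack of $\Bun(L,\cC)$, represent $R\Gamma(W_E\otimes\cL)$ by a map of vector bundles. Serre duality and Lemma \ref{dual} give:
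\begin{equation}\label{serre}
\cX\text{ is standard if and only if }\cX^\vee\text{ is standard.}
\end{equation}

We now make a second induction, on $\vd$. Fix a datum, and assume that every datum with $\vd$ less than $\vd\cX^\vee$ has a standard stack. By \eqref{serre} it suffices to prove that $\cQ\subset\cX$ is standard. By symmetry we take $W=V$.

Fix a non-stacky point $y$. Each non-open orbit $O'\subset V^*$ gives a pair $(P,U)$ as in Section \ref{sec:red}, with $\nu=0$, and $L\times^PU\to\overline{O'}$ is proper and birational. Let $\cX_U$ classify an $L$-bundle of the given type, a reduction of $E_y$ to $P$, and a section $\phi$ of $V_E\otimes\cL(y)$ with $\phi(y)\in U^\perp$.

\begin{lemma}\label{XU}
Each $\cX_U$ is standard.
\end{lemma}
\begin{proof}
By Fact \ref{dictionary} it is the stack of a datum. Its dual classifies points $(E,\psi)$ of $\cX^\vee$ with a reduction of $E_y$ to $P$ such that $\psi(y)\in U$. Thus
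\[
\vd\cX_U^\vee=\vd\cX^\vee+\dim L/P-\operatorname{codim}U=\vd\cX^\vee-\operatorname{codim}O'.
\]
Apply the second induction hypothesis and \eqref{serre}.
\end{proof}

\subsection{Projective Models}
Add a Borel reduction of $E$ at a new point, with no condition on $\phi$. This replaces $\cX$, $\cQ$ and $\cX_U$ by flag bundles over them, for which we keep the same names. By Lemma \ref{perm}(3), Lemma \ref{XU} remains valid and our goal is unchanged. By Fact \ref{dictionary} the new stacks come from root stacks. We choose the new weight small and generic, so that semistable $R$-Higgs bundles of these local types are stable.

Let $\mathcal A$ be a line bundle on $C$ of degree $a\gg0$. Twist $E$ by $\mathcal A^{-1}$ through $h$, and extend the structure group to $R$. A point of $\cX$ then becomes an $R$-Higgs bundle with twist $\cL\otimes\mathcal A^2$. Let $\cF\subset\cX$ be the open substack on which this Higgs bundle is stable.

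\begin{lemma}\label{models}
Let $\cQ'\subset\cQ$ be open and of finite type. For $a\gg0$ we have $\cF\subset\cQ$, and $\cQ'\smallsetminus\cF$ is contained in a standard closed substack of $\cQ'$.
\end{lemma}
\begin{proof}
Let $E_\mu$ be a reduction of $E$ to $P_\mu\subset L$ for which $\phi$ takes values in $V^{\mu\ge0}$. It destabilizes the Higgs bundle if
\begin{equation}\label{destab}
(\deg E_\mu,\mu)-a\,(h,\mu)>0.
\end{equation}
Conversely, the Harder--Narasimhan reduction is unique \cite{DP}, hence invariant under $h$. So every unstable point admits such a reduction, with $\mu$ in a finite set: fixed integral multiples of the Weyl conjugates of the fundamental coweights of $R$.

Suppose $\phi$ lies generically in a non-open orbit, with triple $(e',h',f')$. The cocharacter $\mu=h'-h$ is nonzero and commutes with this triple, so $(h',\mu)=0$ and $(h,\mu)=-(\mu,\mu)<0$. The section $\phi$ determines a reduction to $P_{h'}=P_\mu$, in which it takes values in $V^{h'\ge2}=V^{\mu\ge0}$. Let $\cE^i$ be the graded pieces of $\fr_E$ for the $h'$-filtration. The maps $(\ad\phi)^i:\cE^{-i}\to\cE^i\otimes\cL^i$ are generically bijective. Hence
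\[
(\deg E_\mu,h')=\sum_{i>0}i\,(\deg\cE^i-\deg\cE^{-i})
\]
is bounded below in terms of $\deg\cL$. The number $(\deg E_\mu,h)$ is fixed by the topological type. So \eqref{destab} holds at all these points once $a$ is large, and $\cF\subset\cQ$.

Now take a point of $\cQ'\smallsetminus\cF$ and a destabilizing $\mu$ from the finite set. Since $V^{\mu\ge0}$ meets $O$, the equivariance of $\Delta$ gives $(h,\mu)\ge0$. The first term of \eqref{destab} is bounded above on $\cQ'$, so for large $a$ we must have $(h,\mu)=0$. Then the projection of $\phi$ to $V^\mu$ lies generically in $O$. After conjugation, $\mu$ is therefore a cocharacter of $S$. It is not central in $L$, since $\fr$ is generated by $\fl$, $e$ and $f$.

Every $L^\mu$-orbit in $O\cap V^\mu$ is open, so there is only one. Our point thus lies in the image of the stack $\cP$ for $\nu=\mu$. The pair $(L^\mu,V^\mu)$ has smaller size, so Proposition \ref{reduction}(1) applies. The closed substack $\cQ'\smallsetminus\cF$ is covered by countably many standard closed substacks, hence by finitely many.
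\end{proof}

It remains to show that $\cF$ is standard for $a\gg0$. Define $\cF^+$ in the same way with $\cL(y)$ in place of $\cL$, and take $a$ so large that $\cF^+$ also lies in the open stratum. Both stacks are smooth. They are unions of components of the $\Gm$-fixed point stacks (see \cite[Section 4]{CNS}) of moduli stacks of stable $R$-Higgs bundles. By Fact \ref{moduli}, after passing to the torus torsors described there, they become smooth proper Deligne--Mumford stacks $F$ and $F^+$ with projective coarse spaces. We do not distinguish these from their coarse spaces.

Evaluation at $y$ is a smooth morphism $\mathrm{ev}:F^+\to[V/L]$, and
\begin{equation}\label{ev}
\mathrm{ev}^{-1}(0)=F,\qquad \mathrm{ev}^{-1}(O)=\pi^{-1}\big((C\smallsetminus y)^{(d)}\big),
\end{equation}
where $\pi:F^+\to C^{(d)}$ is the discriminant map. On $F$, the map $\pi$ is the discriminant map of $F$ translated by a multiple of $y$. Its fibers are standard by Proposition \ref{covers}(2). So Proposition \ref{criterion} and the following result complete the proof of Theorem \ref{nilstd}.

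\subsection{Artin Vanishing and the Fourier Transform}
\begin{prop}\label{lefschetz}
For the map $\pi|_F$ we have $\mathbb H^j=\sN^j+\sP_j\mathbb H^j$ for all $j$.
\end{prop}
\begin{proof}
Let $\iota:O\to V$ and $\iota':O^*\to V^*$ be the inclusions of the open orbits, which are complements of hypersurfaces. Let $\cJ$ be the Fourier transform of the perverse sheaf $R\iota'_*\Q[\dim V]$. Gyoja's theorem \cite[Theorem 3.23]{Gy} says that $\cJ$ is the extension by zero of a shifted local system on $O$. This local system is $L$-equivariant, so has finite monodromy, and $\cJ$ underlies an equivariant mixed Hodge module.

The constant sheaf is the only simple subobject of $R\iota'_*\Q[\dim V]$, and the quotient is supported on $V^*\smallsetminus O^*$. Hence the skyscraper $\delta$ at $0$ is the only simple subobject of $\cJ$, and so it is the lowest weight piece. Let $\cK$ be the graded piece of $\cJ$ of weight one higher. Its Fourier transform $\widehat\cK$ is supported on $V^*\smallsetminus O^*$.

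Pull these sheaves back by $\mathrm{ev}$, shifted so as to remain perverse, and keep their names. Then $\delta$ becomes $\Q_F[\dim F]$ up to a twist. Let $w$ be its weight, so that $\cJ/\delta$ has weights greater than $w$. Consider
\[
\rho:\mathbb H^j=H^j(F^+,\delta)\longrightarrow H^j(F^+,\cJ).
\]

{\em Step 1: $\mathbb H^j=\ker\rho+\sP_j\mathbb H^j$.}
By \eqref{ev} and properness, $R\pi_*\cJ$ is extended by zero from the affine variety $(C\smallsetminus y)^{(d)}$. By Artin's theorem, its perverse cohomology sheaves have no cohomology in negative degrees. Therefore $H^j({}^p\tau_{\le j}R\pi_*\cJ)$ surjects onto $H^j(F^+,\cJ)$.

Consider the cone of ${}^p\tau_{\le j}R\pi_*\delta\to{}^p\tau_{\le j}R\pi_*\cJ$. Its $k$-th perverse cohomology is an extension of a subobject of $\pH^{k+1}R\pi_*\delta$ by a subobject of $\pH^kR\pi_*(\cJ/\delta)$. So the cone has weights greater than $w$. It follows that $H^j({}^p\tau_{\le j}R\pi_*\delta)$ surjects onto $W_{w+j}H^j(F^+,\cJ)$. This subspace contains the image of $\rho$, which proves the claim.

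{\em Step 2: $\ker\rho\subset\sN^j$.}
By weights, $\ker\rho$ is the image of $H^{j-1}(F^+,\cK)$ under the connecting morphism $\partial:\cK[-1]\to\delta$. This morphism is pulled back from $[V/L]$, where we now factor it.

Let $p$ be the proper map to $V^*$ from the disjoint union of the varieties $L\times^PU$, over all non-open orbits. Let $\mathcal G$ be the Verdier dual of $\widehat\cK$. It is a sum of intersection complexes of finite local systems, so we may give it a pure structure. Then $H_L^*(V^*,\mathcal G)$ is pure, because a central cocharacter contracts $V^*$ to the origin. The support of $\mathcal G$ lies in the image of $p$. In the spectral sequence of proper descent, only the zeroth column contributes to the lowest weight. So the trace map $H_L^*(p^!\mathcal G)\to H_L^*(\mathcal G)$ is surjective. Writing $\mathbb D$ for dualizing complexes, this map is
\[
\Hom^*(\widehat\cK,Rp_*\mathbb D)\longrightarrow\Hom^*(\widehat\cK,\mathbb D_{V^*}).
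\]
Thus the Fourier transform of $\partial$ factors through a shift of $Rp_*\mathbb D$.

Transforming back, $\partial$ factors through a sum of shifts of the direct images of the constant sheaves on the varieties $L\times^PU^\perp$. An equivariant morphism from such a direct image to a shift of $\delta$ is given by a class in $H_L^*(L/P)$, and all these classes are algebraic. It acts by restricting to the zero section $L/P$, multiplying by the class, and integrating.

Consequently $\ker\rho$ lies in the sum of the images, under algebraic correspondences, of the cohomology of the smooth proper stacks
\[
F_U=F^+\times_{[V/L]}[U^\perp/P].
\]
Each $F_U$ is a torus torsor over an open substack of $\cX_U$. It is standard by Lemma \ref{XU}, so these images lie in $\sN$.
\end{proof}

\section{The Proof of Theorem \ref{main}}
\subsection{Parts (1) and (2)}
Apply Corollary \ref{nilhur} and Theorem \ref{nilstd} to the pair $(G,\fg)$. The stack $\cN$ is Chow generated by $\mathscr H$ and homologically generated by $\mathscr B$. By Lemma \ref{perm}, both properties pass to its stable locus, then to the nilpotent cone $\Lambda\subset M$, and then to $\Lambda^{\Gm}=M^{\Gm}$.

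The Hitchin map is proper, so every point of $M$ has a limit under $\Gm$. The Bia{\l}ynicki-Birula decomposition for Deligne--Mumford stacks \cite{AHR} stratifies $\cM'$ by affine space fibrations over its fixed components. So $M$ has both properties. Hence so does $[(M\times\mathbb A^1)/\Gm]$, and so does $\overline M$, the coarse space of an open substack of it.

Part (2) is now Lemma \ref{polar}. For part (1), apply Chow generation to the diagonal in $\CH(X\times X)$. The assertion about $H^*(M)$ follows because $H^*(\overline M)\to H^*(M)$ is surjective, by purity.

\subsection{Part (3)}
Take $x\in\Sigma$. Let $M$ be the moduli space of Higgs bundles of the given topological type with a Borel reduction at $x$, small generic weights, and residue in the nilradical. Forgetting the reduction gives a morphism $\sigma$ from $M$ to the moduli space of semistable $\omega_C(x)$-twisted Higgs bundles. It is proper, because the Hitchin map of $M$ is. The space $M^{\mathrm{ss}}$ maps finitely and injectively to the same target, and its stable locus $M^{\mathrm s}$ is dense \cite{Fa}.

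Work over the stable locus of the target, and put $b=\dim G/B$. On the level of stacks, $\sigma^{-1}(M^{\mathrm s})$ is a $G/B$-bundle over $M^{\mathrm s}$. It is the zero locus of the residue and has codimension $b$, so its normal bundle restricts to the cotangent bundle on each fiber. Pullback followed by the Gysin map, and restriction followed by integration along the fibers, give morphisms
\[
\Q_{M^{\mathrm s}}(-b)[-2b]\longrightarrow R\sigma_*\Q\longrightarrow\Q_{M^{\mathrm s}}(-b)[-2b].
\]
Their composite is multiplication by $\pm\chi(G/B)\ne0$. By the decomposition theorem, $IH^k(M^{\mathrm{ss}})(-b)$ is a direct summand of $H^{k+2b}(M)$. Now apply part (1). \qed

\begin{remark}
Hurwitz spaces do occur inside these moduli spaces. For the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ of the adjoint groups, $V$ is the space parametrizing cubic, quartic and quintic algebras, respectively. The stacks $\cQ$ are then the quasimap compactifications of Hurwitz spaces studied by Chang \cite{Ch}. The proof of Lemma \ref{models} realizes flag bundles over them as unions of fixed components, and Theorem \ref{nilstd} shows that they satisfy the standard conjectures.
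\end{remark}

\begin{remark}
Corollary \ref{nilhur} and Theorem \ref{nilstd} hold for all graded pairs. So parts (1) and (2) also hold for moduli spaces of cyclic Higgs bundles, and of Higgs bundles for connected real groups, whenever these have the properties in Fact \ref{moduli}.
\end{remark}

\end{document}
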